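\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\mathbf k}
\newcommand{\E}{\mathrm E}
\newcommand{\D}{\mathrm D}
\newcommand{\e}{\mathsf e}
\newcommand{\p}{\mathsf p}
\newcommand{\Fl}{\mathsf S}
\newcommand{\N}{\mathcal N}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\ms}{ss}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
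\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Mean curvature flow of enhanced sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a cotangent bundle with a Calabi--Yau metric, such as $\C^n$, exact Lagrangian branes are modelled by enhanced sheaves. Their mean curvature flow develops singularities, and Joyce conjectured that it has a unique continuation. Here, we use the Lagrangian phase as a perversity, and obtain by truncation a canonical flow, defined for all time on all enhanced sheaves. We prove that it coincides with any family having compact microsupport and moving by mean curvature outside a set of codimension two. Such families are therefore unique through their singularities.

We also show that the flow does not increase the interleaving distance, kills torsion objects in finite time, and obeys the barrier principle.
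\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

On a real analytic manifold, the middle perversity $\mathsf m(k)=-k/2$ gives constructible sheaves a t-structure indexed by half-integers (\cite{Kas16}). D'Agnolo and Kashiwara extended it to enhanced ind-sheaves in \cite{DK19}, and showed that it makes the irregular Riemann--Hilbert correspondence exact. Their construction has a symplectic side. Enhanced sheaves are Tamarkin's model for Lagrangian branes (\cite{Tam18}), and real-indexed t-structures are Bridgeland's slicings (\cite{Bri07}). Moreover, $\mathsf m(k)+n/2$ is the Lagrangian phase of the conormal bundle of a $k$-plane in $T^*\R^n=\C^n$.

The main conjecture relating phases and slicings is due to Thomas--Yau \cite{TY02} and Joyce \cite{Joy15}. In a Calabi--Yau manifold, mean curvature flow preserves Lagrangians (\cite{Smo96}), but singularities cannot be avoided (\cite{Nev13}). Joyce predicts that the flow of an unobstructed brane continues for all time by surgeries, that the continuation is unique and stays in one isomorphism class of the Fukaya category, and that it converges to the Harder--Narasimhan factors. From dimension three on, singular points are expected to persist over intervals of time.

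In this paper, we prove existence in a weak sense, and uniqueness through singularities, for branes given by enhanced sheaves. There is no restriction on the dimension or on the range of the phase.

Let $M$ be a manifold of dimension $n$, with a Calabi--Yau structure on $T^*M$ as in Example~\ref{ex:CY}. Denote by $\pi\theta$ the Lagrangian angle. Let $Y=M\times\R$, with time coordinate $s$ and dual coordinate $\sigma$. We replace a function of the dimension of strata by the function
\[
\p=\sigma-\theta
\]
of graded Lagrangian planes in space-time. The equation $\p=0$ is mean curvature flow, run at speed $1/\pi$. To $\p$ we attach t-structures $(\E^{<c},\E^{\geq c})_{c\in\R}$ on the category $\E(Y)$ of enhanced sheaves. An object $G$ is a \emph{solution} if
\[
G\otimes\kk_{\{s>0\}}\in\E^{\geq0},\qquad G\otimes\kk_{\{s\geq0\}}\in\E^{<-1}.
\]
Our results are the following.
\begin{itemize}
\item[(i)] Any $F\in\E(M)$ is the initial value of a unique solution. This defines a semigroup of functors $\Fl_s$ (Theorem~\ref{thm:exist}). Wherever the microsupport of a solution is a smooth family of Legendrians, it moves by mean curvature.
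\item[(ii)] Conversely, assume that the microsupport of $G$ is proper over time and moves by mean curvature outside a set of codimension two. Then
\[
G|_b\simeq\Fl_{b-a}(G|_a)\quad\text{for }a\leq b
\]
(Theorem~\ref{thm:unique}). No model or rate is assumed at the singularities.
\item[(iii)] The flow does not increase the interleaving distance. It keeps a compact smooth brane in its isomorphism class modulo torsion, and it kills torsion objects in finite time (Theorem~\ref{thm:metric}).
\item[(iv)] The microsupport of $\Fl_sF$ cannot cross a smooth barrier (Theorem~\ref{thm:barrier}). For the Stenzel metric on $T^*S^n$, it follows that any closed exact Lagrangian tends to the zero section in the Hausdorff distance.
\end{itemize}
We do not prove Joyce's conjecture in its original form. We have no regularity theorem for $\Fl_sF$, whose microsupport might fail to be Legendrian, and no general convergence theorem. Nor do we treat compact Calabi--Yau manifolds.

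Earlier work continues the flow through particular singularities: stable cones in \cite{Beh11}, pairs of planes in \cite{BM17}, and neck pinches of surfaces in \cite{LSS22,LO23} (see also \cite{Sze26}). Invariance of Floer cohomology along the flow is studied in \cite{PW18}, and a categorical flow is part of the programme of \cite{HKKP26}. The level set flow of \cite{CGG91,ES91,AS96} exists for all time, but it carries no brane structure. Our definition is modelled on viscosity solutions, with truncation in the place of Perron's method.

The main step is the microlocal criterion of Theorem~\ref{thm:crit}, an analogue of the characterization of perverse sheaves in \cite[\S10.3]{KS90}. To prove it, we show that an obstruction cannot be carried by a set which is too small to be coisotropic. This idea comes from the involutivity theorems of \cite{KS90,KMS03,GV24}.

The paper is organized in four sections.

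Section~\ref{se:enh} collects known facts on enhanced sheaves and contact isotopies.

Section~\ref{se:perv} constructs the t-structures associated with a phase.

Section~\ref{se:crit} proves the microlocal criterion.

Section~\ref{se:flow} constructs the flow and establishes its properties.

\section*{Notations}

We fix a field $\kk$. Manifolds and functions are of class $C^\infty$.

For a manifold $X$, we write $\D(X)$ for the stable $\infty$-category of unbounded complexes of sheaves of $\kk$-vector spaces, $\fib$ for the fibre of a morphism, and $\Hom=H^0\RHom$. We use the microlocal theory of \cite{KS90}. For its extension to this setting, see \cite{RS18,JT17,Kuo23}.

The number of negative eigenvalues of a symmetric matrix $A$ is $\ind A$.

\section{Enhanced sheaves}\label{se:enh}

The material of this section is known. We refer to \cite{Tam18,GS14} for enhanced sheaves, and to \cite{GKS12,Gui23,Kuo23} for the action of contact isotopies.

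\subsection{Translations}
Let $X$ be a manifold, and let $(x,t;\xi,\tau)$ be coordinates on $T^*(X\times\R)$. The category $\E(X)\subset\D(X\times\R)$ of \emph{enhanced sheaves} is the left orthogonal of the objects with microsupport in $\{\tau\leq0\}$. It is generated under shifts and colimits by the $\kk_{U\times[a,+\infty)}$ with $U$ open.

For $F\in\E(X)$, let $\ms(F)\subset J^1X$ be the image of $\mathrm{SS}(F)\cap\{\tau>0\}$ by $(x,t;\xi,\tau)\mapsto(x,-\xi/\tau,t)$. If $\ms(F)$ is empty over an open set of $X$, then $F$ vanishes there. Two objects are \emph{isomorphic at} $p\in J^1X$ if they are joined by a zigzag of morphisms whose cones $C$ satisfy $p\notin\ms(C)$.

For functions $u$ and $\varphi\leq\psi$ on $X$, with $\psi-\varphi$ compactly supported, set
\[
\e^u=\kk_{\{t\geq u\}},\qquad
\e^{\varphi,\psi}=\kk_{\{\varphi\leq t<\psi\}}=\fib(\e^\varphi\to\e^\psi).
\]
Then $\ms(\e^u)=j^1u$, and the $\e^{\varphi,\psi}$ also generate $\E(X)$.

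For a function $g$ on $X$, let $T_g$ be the direct image by $(x,t)\mapsto(x,t+g(x))$. For $g\leq g'$ there is a natural morphism $T_g\to T_{g'}$. Let $(g_m)$ be an increasing sequence. One checks on generators that
\begin{equation}\label{eq:colim}
\varinjlim_m T_{g_m}F\simeq
\begin{cases}
T_gF&\text{if }g_m\to g,\\
F\otimes\kk_{A\times\R}&\text{if $g_m=0$ on a closed set $A$, and $g_m\to+\infty$ off $A$.}
\end{cases}
\end{equation}

An object $F$ is \emph{torsion} if $F\to T_eF$ vanishes for some constant $e\geq0$. The \emph{interleaving distance} $d(F,F')$ is the infimum of $a+b$ over the $a,b\geq0$ for which there are morphisms $F\to T_aF'$ and $F'\to T_bF$ whose two composites are the natural morphisms (cf.\ \cite{AI20}).

\subsection{Contact isotopies}
From now on, $M$ is a connected manifold of dimension $n\geq1$ and $Y=M\times\R_s$. For $G\in\E(Y)$ and an interval $J$, set $G_J=G\otimes\kk_{\{s\in J\}}$. Let $G|_a\in\E(M)$ be the restriction to $s=a$. Put
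\[
\alpha=dt-\xi\,dx-\sigma\,ds,\qquad P=J^1M\times\R_s,
\]
and let $\rho\colon J^1Y\to P$ be the map forgetting $\sigma$.

The Hamiltonian of a contact isotopy $(\Phi_\lambda)$ of $J^1Y$ is $h_\lambda=\alpha(\partial_\lambda\Phi_\lambda)$. We call the isotopy \emph{admissible} if $h_\lambda$ is independent of $\sigma$ and, locally uniformly in $(\lambda,s)$:
\begin{itemize}
\item[(a)] it depends only on $(\lambda,x,s)$ outside a compact subset of $T^*M$;
\item[(b)] $\partial_th_\lambda=0$ for $|t|$ large.
\end{itemize}
Admissible isotopies form a group. They are families, indexed by $s$, of contact isotopies of $J^1M$.

Let $\Phi$ be admissible or compactly supported. By \cite[Theorem 3.7, Remark 3.9]{GKS12}, it defines auto-equivalences $K_{\Phi_\lambda}$ of $\D(Y\times\R)$ which preserve $\E(Y)$. We write $K_\Phi=K_{\Phi_1}$. We use the following properties (see \cite[Propositions 3.12, 4.8]{GKS12} and \cite[\S3]{Kuo23}).
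\begin{itemize}
\item[(Q1)] The functors $K_\Phi$ are compatible with composition, and $\ms(K_\Phi G)=\Phi(\ms G)$. The Hamiltonian $g(x,s)$ gives $T_g$. In the admissible case, $K_\Phi$ commutes with restriction to $s=a$.
\item[(Q2)] The family $(K_{\Phi_\lambda}G)_\lambda$ depends only on the values of $h_\lambda$ near $\Phi_\lambda(\ms G)$. If $\Phi_\lambda(j^1u)=j^1u_\lambda$ for all $\lambda$, the family of $\e^u$ is $(\e^{u_\lambda})_\lambda$.
\item[(Q3)] If $h_\lambda\geq0$, there are \emph{continuation morphisms} $K_{\Phi_\lambda}G\to K_{\Phi_\mu}G$ for $\lambda\leq\mu$. They are natural in $G$, compatible with concatenation and with (Q2), and invariant under homotopies of non-negative paths. For translations they are the natural morphisms. They are all invertible if and only if $h_\lambda$ vanishes on $\Phi_\lambda(\ms G)$ for all $\lambda$.
\end{itemize}

\subsection{Gradings}\label{sse:grad}
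Let $X$ be $M$ or $Y$. We identify the contact hyperplanes of $J^1X$ with the tangent spaces of $T^*X$. In coordinates, the Lagrangian planes transverse to the vertical are the graphs $\ell_A$ of symmetric matrices. They form a contractible set. A \emph{graded plane} is a point of the fibrewise universal cover of the Lagrangian Grassmannian, based at this set. Contact isotopies act on graded planes.

We normalize the deck transformation $[1]$ as follows: when one eigenvalue of $A$ passes from $+\infty$ to $-\infty$, the plane $\ell_A$ continues as some $\ell_{A'}[1]$. The Maslov index is the locally constant function of transverse pairs with
\[
i(\ell_A[m],\ell_B[m'])=\ind(A-B)-m+m'.
\]

Let $G\in\E(Y)$. A point $p\in\ms(G)$ is \emph{regular} if, near $p$, the set $\ms(G)$ is a Legendrian submanifold on which $ds\neq0$. An admissible isotopy makes this germ a graph. Hence, by \cite[Proposition 6.6.1]{KS90},
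\begin{equation}\label{eq:model}
G\simeq K_\Psi(V\otimes\e^u)\quad\text{at }p=\Psi(j^1u(y)),
\end{equation}
with $\Psi$ admissible and $V\neq0$ a graded vector space. The \emph{gradings} of $G$ at $p$ are the planes $\Psi_*\ell_{\Hess u(y)}[m]$ with $V^{-m}\neq0$.

By the theory of pure sheaves (\cite[\S7.5]{KS90}), the gradings are independent of the choices and compute the Morse groups. Namely, suppose that $j^1\varphi$ passes through $p$, with tangent plane transverse to that of $\ms(G)$ in the contact hyperplane. Then the stalk of $\RG_{\{t\geq\varphi\}}G$ under $p$ is concentrated in the degrees $i(\ell,\ell_{\Hess\varphi})$, where $\ell$ runs over the gradings at $p$.

\section{The phase as a perversity}\label{se:perv}

A perversity is a function on strata which satisfies a monotonicity condition. Here, we consider functions on graded planes, and the condition is expressed by the Maslov index.

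\subsection{Phases}
\begin{definition}
A \emph{phase} is a continuous function $\theta$ on the graded planes of $T^*M$ such that $\theta(\ell[1])=\theta(\ell)+1$, and $\theta(\ell')-\theta(\ell)\leq i(\ell,\ell')$ for all transverse pairs.
\end{definition}

\begin{example}\label{ex:CY}
Consider a Calabi--Yau structure on $T^*M$ with K\"ahler form $dx\wedge d\xi$ and parallel volume form $\Omega$. Assume that $\Omega^2$ has a continuous argument on the vertical planes, as is the case if $H^1(M;\mathbb Z)=0$. Then $\Omega$ has a continuous argument $\pi\theta$ on graded planes. This $\theta$ is a phase, since $\pi\bigl(i(\ell,\ell')-\theta(\ell')+\theta(\ell)\bigr)$ is a sum of $n$ angles in $(0,\pi)$.

For $\C^n$ one has $\pi\theta(\ell_A)=\tr\arctan A$. Thus, for an affine $k$-plane $N\subset\R^n$, the object $\kk_{N\times[0,+\infty)}$ has phase $(n-k)/2$. For $f$ holomorphic on $\R^n=\C^{n/2}$, the exponential $\e^{\operatorname{Re}f}$ has phase $0$.
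\end{example}

We fix a phase $\theta$. Let $\ell$ be a graded plane at $p\in J^1Y$ on which $ds\neq0$. Its reduction $\bar\ell$ is the image of $\ell\cap\ker ds$ in $T(T^*M)$. The fibres of reduction are affine spaces. So $\bar\ell$ has a grading, continuous in $\ell$, for which $\ell_A[m]$ reduces to $\ell_{A_{xx}}[m]$. The \emph{level} of $\ell$ is
\[
\p(\ell)=\sigma(p)-\theta(\bar\ell).
\]
The shift $[1]$ subtracts $1$ from the level, and $T_{g(s)}$ adds $g'(s)$.

\begin{lemma}\label{lem:index}
For a transverse pair of such planes, $i(\ell,\ell')\geq\p(\ell)-\p(\ell')$.
\end{lemma}
\begin{proof}
By continuity, we may take $\ell=\ell_A[m]$ and $\ell'=\ell_B[m']$ with $A_{xx}-B_{xx}$ invertible. Since $\ind(A-B)\geq\ind(A_{xx}-B_{xx})$, we get
$i(\ell,\ell')\geq i(\bar\ell,\bar\ell')\geq\theta(\bar\ell')-\theta(\bar\ell)$.
\end{proof}

A Legendrian of $J^1Y$ on which $ds\neq0$ is a family of Legendrians $\Lambda_s\subset J^1M$, and $\sigma$ is the value of $dt-\xi\,dx$ on its velocity. In Example~\ref{ex:CY}, the mean curvature vector of a Lagrangian is $\pi J\nabla\theta$. Hence $\p=0$ says that the projections of the $\Lambda_s$ to $T^*M$ move by $1/\pi$ times their mean curvature, and it fixes their primitives. For a graph in $\C^n$ it reads $\pi\,\partial_su=\tr\arctan\Hess_xu$.

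\subsection{T-structures}
\begin{definition}
A \emph{cell} is an object $C=K_\Phi\e^{\varphi,\psi}[m]$ of $\E(Y)$, given with this presentation, where $\Phi$ is admissible. Set $\varphi_\lambda=\varphi+\lambda(\psi-\varphi)$. The \emph{planes} of $C$ are
\[
\Phi_*\ell_{\Hess\varphi_\lambda(y)}[m]\quad\text{at }\Phi(j^1\varphi_\lambda(y)),\qquad
y\in\supp(\psi-\varphi),\ \lambda\in[0,1].
\]
Their base points form the \emph{trace} of $C$. We say that $C$ has level $<c$ if all its planes do.

Let $\E^{<c}\subset\E(Y)$ be generated under colimits and extensions by the cells of level $<c$. Let $\E^{\geq c}\subset\E(Y)$ be its right orthogonal.
\end{definition}

For an open interval $I$, we say that $G\in\D(Y\times\R)$ has \emph{level $\geq c$ over $I$} if $\Hom(C,G)=0$ for all cells $C$ of level $<c$ supported in $\{s\in I\}$. These cells are stable by $[1]$, so it amounts to asking that $\RHom(C,G)$ be in degrees $\geq1$. The objects of $\E^{\geq c}$ are the enhanced sheaves of level $\geq c$ over $\R$.

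\begin{lemma}\label{lem:small}
Given an open cover of $J^1Y$, any cell of level $<c$ is a finite iterated extension of cells of level $<c$, each with trace in one member of the cover.
\end{lemma}
\begin{proof}
Take a fine partition of unity $(\chi_i)$ on $\supp(\psi-\varphi)$. For $N$ large, insert between $\varphi$ and $\psi$ the functions $\varphi+(j+\chi_1+\dots+\chi_i)(\psi-\varphi)/N$, $0\leq j<N$. Each is within $O(1/N)$ of $\varphi_{j/N}$ in the $C^2$ norm.
\end{proof}

\begin{proposition}\label{pro:t}
Let $c,r\in\R$.
\begin{itemize}
\item[(i)] The pair $(\E^{<c+1},\E^{\geq c})$ is a classical t-structure on $\E(Y)$, and $\E^{<c}[1]=\E^{<c-1}$.
\item[(ii)] If $g'(s)\leq r$, then $T_g\E^{<c}\subset\E^{<c+r}$. If $g'(s)\geq r$ and $G$ has level $\geq c$ over $I$, then $T_gG$ has level $\geq c+r$ over $I$.
\item[(iii)] One has $\bigcap_c\E^{\geq c}=0$.
\item[(iv)] The objects of level $\geq c$ over $I$ are stable by limits and by filtered colimits.
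\end{itemize}
\end{proposition}
\begin{proof}
Since the cells form a set, (i) follows from \cite[Proposition 1.4.4.11]{Lur17}. Statement (ii) follows from the effect of $T_g$ on levels. Statement (iii) holds because the cells generate $\E(Y)$.

In (iv), the case of limits is clear. Consider a cell $K_\Phi\e^{\varphi,\psi}[m]$ of level $<c$. It keeps level $<c$ when a small constant $\eps$ is added to $\varphi$ and $\psi$. With $G'=K_\Phi^{-1}G$, set
\begin{align*}
O(\eps)&=\RG(\{t<\psi+\eps\},\{t<\varphi+\eps\};G')=\RHom(\e^{\varphi+\eps,\psi+\eps},G'),\\
Q(\eps)&=\RG(\{t\leq\psi+\eps\},\{t\leq\varphi+\eps\};G')=\RG(G'\otimes\kk_{\{\varphi+\eps<t\leq\psi+\eps\}}).
\end{align*}
These are the global sections of sheaves supported in a fixed compact set. The open and closed pairs are interlaced, so that
\[
Q(\eps)\simeq\varinjlim_{\eps'\downarrow\eps}O(\eps'),\qquad
O(\eps)\simeq\varprojlim_{\eps'\uparrow\eps}Q(\eps').
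\]
Hence $O(\eps)$ is in degrees $>-m$ for all $\eps$ near $0$ if and only if the same holds for $Q(\eps)$. Finally, $Q(\eps)$ commutes with colimits in $G$.
\end{proof}

By (iv), the cohomology functors of these t-structures commute with filtered colimits, and filtered colimits are exact in the hearts. We shall not need the axioms of continuity in $c$ of \cite{Kas16,DK19}.

\subsection{Cutting off in time}
\begin{lemma}\label{lem:cut}
Let $a,b\in\R$.
\begin{itemize}
\item[(i)] If $A\in\E^{<c}$, then $A_{[a,+\infty)}$ and $A_{(-\infty,b)}$ belong to $\E^{<c}$.
\item[(ii)] If $G\in\E(Y)$ has level $\geq c$ over $I$, so do $G_{(a,+\infty)}$ and $G_{(-\infty,b]}$. If moreover $[a,b]\subset I$, then $G_{(a,b]}\in\E^{\geq c}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $g(s)$ be non-increasing, positive for $s<a$ and zero for $s\geq a$. By \eqref{eq:colim}, $A_{[a,+\infty)}\simeq\varinjlim_mT_{mg}A$, and this belongs to $\E^{<c}$. The same argument with a non-decreasing function treats $G_{(-\infty,b]}$.

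For a cell $C$, we also get $\RHom(C,\RG_{\{s\geq a\}}G)\simeq\varprojlim_m\RHom(T_{mg}C,G)$. So $\RG_{\{s\geq a\}}G$ has level $\geq c$ over $I$, for any $a$. Hence so does
\[
G_{(a,+\infty)}\simeq\varinjlim_{a'\downarrow a}\RG_{\{s\geq a'\}}G.
\]
For $G'\in\E^{\geq c}$, the complex
$\RHom(A_{(-\infty,b)},G')\simeq\varprojlim_{b'\uparrow b}\RHom(A,G'_{(-\infty,b']})$
is in degrees $\geq1$. This completes (i). The last assertion follows from Lemma~\ref{lem:small}, applied to the cover by $\{s\in I\}$ and $\{s\notin[a,b]\}$.
\end{proof}

\section{A microlocal criterion}\label{se:crit}

We compare here the t-structures with the levels of the gradings. The comparison in one direction holds for any object. In the other direction it holds when the singular set is small.

\subsection{Regular points}
\begin{lemma}\label{lem:morse}
Let $C$ be a cell of level $<c$ and $G\in\E(Y)$. Let $\Sigma\subset J^1Y$ be a countable union of submanifolds of dimension $\leq n$. Assume that, near the trace of $C$, all points of $\ms(G)\setminus\Sigma$ are regular, with gradings of level $\geq c$. Then $\RHom(C,G)$ is in degrees $\geq1$.
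\end{lemma}
\begin{proof}
Write $C=K_\Phi\e^{\varphi,\psi}[m]$ and $G'=K_\Phi^{-1}G$. If $g_k$ increases to $0$, then $\e^{\varphi,\psi}\simeq\varinjlim\e^{\varphi+g_k,\psi+g_k}$. So we may add to $\varphi$ and $\psi$ a generic function which is $C^2$-close to a small negative constant.

The map $(\lambda,y)\mapsto\Phi(j^1\varphi_\lambda(y))$ goes from dimension $n+2$ to dimension $2n+3$. By jet transversality, we may assume that on $[0,1]\times\supp(\psi-\varphi)$ it misses $\Sigma$, and that it meets $\ms(G)$ transversally, at finitely many points with $0<\lambda<1$. At such a point, transversality means that $\psi(y)>\varphi(y)$ and that the two Legendrian tangent planes are transverse.

Apply the non-characteristic deformation lemma \cite[Proposition 2.7.2]{KS90} to $G'$ and the open sets $\{t<\varphi_\lambda\}$. It shows that $\RHom(\e^{\varphi,\psi},G')$ is an iterated extension of the Morse groups at these points. By \S\ref{sse:grad}, they contribute to $\RHom(C,G)$ in degrees $i(\ell,\ell')$, where $\ell$ is a grading of $G$ and $\ell'$ is a plane of $C$. These degrees are positive by Lemma~\ref{lem:index}.
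\end{proof}

\begin{lemma}\label{lem:local}
Let $G$ and $G^0$ be isomorphic at $p$. There is a neighbourhood $W$ of $p$ such that
$\fib(G\to K_\Phi G)\simeq\fib(G^0\to K_\Phi G^0)$
for any non-negative isotopy $\Phi$ compactly supported in $W$.
\end{lemma}
\begin{proof}
Choose $W$ disjoint from $\ms(C)$ for all the cones $C$ in the zigzag. By (Q3), the exact functor $\fib(\mathrm{id}\to K_\Phi)$ kills these cones.
\end{proof}

\begin{proposition}\label{pro:nec}
Let $\ell$ be a grading of $G\in\E(Y)$ at a regular point $p$.
\begin{itemize}
\item[(i)] If $G\in\E^{\geq c}$, then $\p(\ell)\geq c$.
\item[(ii)] If $G\in\E^{<c-1}$, then $\p(\ell)\leq c$.
\end{itemize}
\end{proposition}
\begin{proof}
Use \eqref{eq:model}, and let $\kk[m]$ be a summand of $V$ giving $\ell$. Take a $C^2$-small function $w\geq0$ on $Y$, supported near $y$, with $w(y)>0$. Cut off the Hamiltonian $w$ outside a small neighbourhood of $j^1u(y)$, and conjugate its flow by $\Psi$. By Lemma~\ref{lem:local}, the flows for times $1$ and $-1$ give morphisms
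\[
V\otimes K_\Psi\e^{u,u+w}\longrightarrow G\longrightarrow V\otimes K_\Psi\e^{u-w,u}[1].
\]
The point $p$ is not in the microsupport of either cone. Hence both morphisms are non-zero on the summand $\kk[m]$.

(i) If $\p(\ell)<c$, then $K_\Psi\e^{u,u+w}[m]$ is a cell of level $<c$. So $G\notin\E^{\geq c}$.

(ii) Assume $\p(\ell)>c$, and set $C'=K_\Psi\e^{u-w,u}[m]$. Near $\ms(C')$, the gradings of $K_\Psi\e^{u-w}[m]$ and of $K_\Psi\e^u[m]$ have level $>c$. By Lemma~\ref{lem:morse}, $\Hom(C,C')=0$ for any cell $C$ of level $<c$ whose trace is close to $\ms(C')$ or disjoint from it. Then Lemma~\ref{lem:small} gives $C'\in\E^{\geq c}$. As $\Hom(G,C'[1])\neq0$, we get $G\notin\E^{<c-1}$.
\end{proof}

The shift by one in (ii) comes from the upper sheet of $\e^{\varphi,\psi}$. The same shift separates the two intermediate t-structures of \cite[\S3.4]{DK19}.

\subsection{Tame objects}
\begin{definition}\label{def:tame}
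An object $G\in\E(Y)$ is \emph{tame} over an open interval $I$, with singular set $Z$, if the following hold over $I$:
\begin{itemize}
\item[(a)] the map $s\colon\ms(G)\to I$ is proper;
\item[(b)] $Z\subset P$ is closed, and is contained in a countable union of submanifolds of dimension $<n$;
\item[(c)] each point of $P\setminus Z$ has at most one preimage in $\ms(G)$, and this preimage is regular.
\end{itemize}
\end{definition}

The regular part has dimension $n+1$, so that (b) means codimension two. Isolated singular points of space-time are always allowed, and so are moving singular points if $n\geq2$.

\begin{theorem}\label{thm:crit}
Let $G$ be tame over $I$ with singular set $Z$, and let $[a,b]\subset I$.
\begin{itemize}
\item[(i)] If the gradings of $G$ over $I$ and off $Z$ have level $\geq c$, then $G_{(a,b]}\in\E^{\geq c}$.
\item[(ii)] If they have level $\leq c$, then $G_{[a,b)}\in\E^{<c-1}$.
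\end{itemize}
\end{theorem}
\begin{proof}[Plan of the proof]
(i) The set $\rho^{-1}Z$ lies in a countable union of submanifolds of dimension $\leq n$. So the statement follows from Lemmas~\ref{lem:morse} and \ref{lem:cut}.

(ii) Here $G$ has to be compared with arbitrary objects of $\E^{\geq c-1}$, and transversality is not available. We prove in Proposition~\ref{pro:remove} that small non-negative isotopies have fibres in $\E^{<c}$, under a strict bound on the levels. The statement is deduced in \S\ref{sse:end}.
\end{proof}

\subsection{Small isotopies}\label{sse:small}
Let $B\subset P$ be an open set which is relatively compact over $I$ and over a coordinate chart of $M$. Let $\N$ be a small open ball around $0$ in $C_c^\infty(B)$, for the $C^2$ norm. We use generating functions in the manner of \cite{Cha95}. For $f\in\N+\R$, define diffeomorphisms of $P$, preserving $s$, by
\begin{align*}
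a_f(x,\xi,t)&=(x+v,\ \xi,\ t+\xi\cdot v),\qquad v=f_\xi/(1+f_t),\\
b_f(x,\xi,t)&=(x,\ (1+f_t)\xi+f_x,\ t+f).
\end{align*}
Let $f$ depend on a parameter $\lambda$, and set $\alpha_0=dt-\xi\,dx$. A direct computation gives
\[
b_f^*\alpha_0-(1+f_t)\,a_f^*\alpha_0=f_s\,ds+f_\lambda\,d\lambda .
\]
Thus $\Phi_f=b_f\circ a_f^{-1}$ lifts to a contact transformation of $J^1Y$, by $\sigma\mapsto(1+f_t)\sigma+f_s$. A path of functions gives an admissible isotopy, with Hamiltonian $(\partial_\lambda f)\circ b_f^{-1}$.

Set $G^f=K_{\Phi_f}G$. By (Q3) and convexity, $f\leq f'$ gives a morphism $G^f\to G^{f'}$, and these morphisms are compatible with composition. For $r\in\R$ one has $a_{f+r}=a_f$ and $G^{f+r}=T_rG^f$.

Until the end of \S\ref{sse:remove}, we assume that $G$ is tame and that its gradings over $B\setminus Z$ have level $\leq c'$, with $c'<c$. We take $\N$ so small that the corresponding gradings of all the $G^f$ have level $\leq(c+c')/2$. Since $\theta$ is continuous and $\theta(\ell[1])=\theta(\ell)+1$, the radius of $\N$ can be chosen in terms of $B$, $c-c'$, and a bound for $\sigma$ on $\ms(G)$ over $B$.

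For $S\subset P$, set $S_f=a_f^{-1}(S)$. Write $f\lhd_Sf'$ if $f\leq f'$ and $f'-f$ is compactly supported in $B\setminus S_f$. In this case $S_g=S_f$ for all $g$ on the segment from $f$ to $f'$.

\begin{definition}
A closed set $S$ is a \emph{carrier} if $\fib(G^f\to G^{f'})\in\E^{<c}$ whenever $f\lhd_Sf'$.
\end{definition}

\begin{lemma}\label{lem:carrier}
There is a smallest carrier, and it is contained in $Z$.
\end{lemma}
\begin{proof}
(i) A closed set $S$ is a carrier as soon as the following holds. For any $f\in\N$ and $q\in B\setminus S_f$, there is a neighbourhood $U$ of $q$ such that $\fib(G^g\to G^{g'})\in\E^{<c}$ whenever $g\leq g'$ are sufficiently $C^3$-close to $f$ and $\supp(g'-g)\subset U$.

Indeed, given $f_0\lhd_Sf_1$, one cuts the segment between them into short pieces by compactness. One then splits each piece by a partition of unity, as in Lemma~\ref{lem:small}.

(ii) It follows from (i) that any intersection of carriers is a carrier.

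(iii) Let us check (i) for $Z\cap\overline B$. If $a_f(q)\notin\rho(\ms G)$, then $G^g\to G^{g'}$ is invertible for $U$ small, by properness and (Q3).

Otherwise, there is a single point $p\in\ms(G)$ over $a_f(q)$. Let $G^0=K_\Psi(V\otimes\e^u)$ be as in \eqref{eq:model}, and let $(g_\lambda)$ be the segment from $g$ to $g'$. Over $b_{g_\lambda}(U)$, the microsupports of $G^{g_\lambda}$ and $(G^0)^{g_\lambda}$ are close to $\Phi_f(p)$. By (Q2), we may therefore cut off the Hamiltonian in $\sigma$. Then Lemma~\ref{lem:local}, conjugated by $\Phi_g$, allows us to replace $G$ with $G^0$.

Set $\Psi'=\Phi_f\Psi$. The transformation $\Psi'^{-1}\Phi_{g_\lambda}\Psi$ is close to the identity and compactly supported in $P$. So it sends $j^1u$ to some $j^1u_\lambda$. The function $u_\lambda$ is $C^2$-close to $u$ and non-decreasing in $\lambda$, and $u_1-u_0$ is supported near $y$. The fibre is thus $V\otimes K_{\Psi'}\e^{u_0,u_1}$, which is a direct sum of cells of level $<c$.
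\end{proof}

\subsection{Removing the singular set}\label{sse:remove}
The next lemma involves no sheaves. It says that an isotopy which is positive on a small submanifold can be approximated by commutators of isotopies supported away from it. We shrink $\N$ once more, in a way which only depends on $B$.

\begin{lemma}\label{lem:chain}
Let $S$ be closed and $W\subset B$ open. Assume that $S\cap W$ lies in a closed submanifold $Z_0$ of $W$ of dimension $<n$. Let $f_0\lhd_{S\setminus W}f_1$ and $\eps>0$. Then there is a finite chain from $f_1-\eps$ to $f_0$ in
\[
\mathcal O=\{g\in\N+\R\,;\ f_0-2\eps<g<f_1+\eps\},
\]
in which each step from $g$ to $g'$ satisfies $g\leq g'$ or $g'\lhd_Sg$.
\end{lemma}
\begin{proof}
Write $g\preceq g'$ if there is such a chain from $g$ to $g'$.

(i) Let $(g_\lambda)_{\lambda\in[0,1]}$ be a piecewise smooth path in a finite dimensional part of $\mathcal O$. Assume that $\dot g_\lambda<0$ on $S_{g_\lambda}$ and outside $B$. We claim that $g_1\preceq g_0$.

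Fix $\lambda_0$ in a smooth piece. The set $\{\dot g_{\lambda_0}\geq0\}$ is compact in $B\setminus S_{g_{\lambda_0}}$. Choose $w\geq0$ compactly supported in this open set, with $\dot g_{\lambda_0}<w$ everywhere. For $\lambda<\mu$ near $\lambda_0$, we have
\[
g_\mu\leq g_\lambda+(\mu-\lambda)w,\qquad g_\lambda\lhd_Sg_\lambda+(\mu-\lambda)w.
\]
So $g_\mu\preceq g_\lambda$, and the claim follows by compactness.

(ii) Let $f\in\mathcal O$, and let $w\in C^\infty_c(B)$ satisfy $\supp w\cap S_f\subset W_f$. Let $\mathcal J$ be the space of functions in $C_c^\infty(W_f)$ which vanish on $(Z_0)_f$. They vanish on $S_f$. For $H,K\in\mathcal J$, set
\[
X_K=\frac{d}{d\delta}\Big|_{\delta=0}a_{f+\delta K}^{-1}\circ a_f,\qquad
\{H,K\}=X_KH-X_HK.
\]
At each point, $\{H,K\}$ is an alternating form in the differentials of $H$ and $K$ with respect to the $2n+1$ variables $(x,\xi,t)$. For $f=0$ it is
\[
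H_\xi\cdot(K_x+\xi K_t)-K_\xi\cdot(H_x+\xi H_t),
\]
which has rank $2n$. So it has rank $2n$ for all $f$, if $\N$ is small. Its isotropic subspaces then have dimension $\leq n+1$.

At a point of $(Z_0)_f$, the differentials of the elements of $\mathcal J$ fill a space of dimension $\geq n+2$. Hence some bracket is positive there. Moreover, $\{\chi H,\chi K\}=\chi^2\{H,K\}$ on $(Z_0)_f$ for any function $\chi$. By compactness of $\supp w\cap S_f$, we find finitely many $H_j,K_j\in\mathcal J$ such that
\[
\beta=\sum\nolimits_j\{H_j,K_j\}\geq w\quad\text{on }S_f.
\]

(iii) With $f$ and $w$ as in (ii), and $\kappa>0$, let us show that
\begin{equation}\label{eq:step}
f+\delta^2(w-\kappa)\preceq f\quad\text{for all small }\delta>0.
\end{equation}
Let $(u_\lambda)$ be a loop in $\mathcal J$ based at $0$, which runs successively around the parallelograms spanned by $H_j$ and $K_j$. We orient them so that $\int_0^1X_{u_\lambda}\dot u_\lambda\,d\lambda=-\beta$. Set
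\[
g_\lambda=f+\delta u_\lambda-\delta^2\int_0^\lambda X_{u_\mu}\dot u_\mu\,d\mu-C\delta^3\lambda .
\]
A point of $S_{g_\lambda}$ has the form $q+\delta X_{u_\lambda}(q)+O(\delta^2)$ with $q\in S_f$. Since $\dot u_\lambda(q)=0$, the terms of order $\delta^2$ in $\dot g_\lambda$ cancel at this point. So $\dot g_\lambda=O(\delta^3)-C\delta^3$ on $S_{g_\lambda}$, with a bound independent of $C$. For $C$ large, (i) gives
\[
g_1=f+\delta^2\beta-C\delta^3\preceq f.
\]
The segment from $g_1$ to $f+\delta^2(w-\kappa)$ has velocity $\delta^2(w-\beta-\kappa)+C\delta^3$. For $\delta$ small, this is negative on a fixed neighbourhood of $S_f$ and outside $B$. Applying (i) again, we get \eqref{eq:step}. The chain can be taken within $O(\delta)$ of $f$, and it can be translated by constants.

(iv) Take $w=f_1-f_0$ and $\kappa=\eps/2$. The hypothesis of (ii) holds for each $f=f_0+\lambda(w-\kappa)$ with $\lambda\in[0,1]$. Consider the set of those $\lambda$ for which
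\[
f_0+\lambda(w-\kappa)-\kappa'\preceq f_0\quad\text{for all }\kappa'\in(0,\kappa].
\]
It contains $0$. It is closed, since $\leq$ implies $\preceq$. By (iii), with any $\lambda<1$ it contains all slightly larger numbers. So it contains $1$, and $f_1-\eps\preceq f_0$.
\end{proof}

\begin{proposition}\label{pro:remove}
One has $\fib(G^f\to G^{f'})\in\E^{<c}$ for all $f\leq f'$ in $\N$.
\end{proposition}
\begin{proof}
Let $S\subset Z$ be the smallest carrier. We have to show that $S\cap B=\varnothing$. Otherwise, Baire's theorem gives an open set $W$ as in Lemma~\ref{lem:chain} with $S\cap W\neq\varnothing$. We get a contradiction by showing that $S\setminus W$ is a carrier.

Let $H^i$ be the cohomology functors of $(\E^{<c+1},\E^{\geq c})$, and set $h^i(g)=H^i(G^g)$. By Proposition~\ref{pro:t}~(iii), the fibre of $G^g\to G^{g'}$ is in $\E^{<c}$ if and only if
\begin{equation}\label{eq:coh}
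h^i(g)\to h^i(g')\text{ is a monomorphism for $i\geq0$ and an epimorphism for $i\geq-1$.}
\end{equation}
This holds when $g\lhd_Sg'$. Also, $h^i(g)\simeq\varinjlim_{\eps\downarrow0}h^i(g-\eps)$ by \eqref{eq:colim} and Proposition~\ref{pro:t}~(iv).

Let $f_0\lhd_{S\setminus W}f_1$, and take a chain as in Lemma~\ref{lem:chain}. For $i\geq0$, the kernel of $h^i(f_0-2\eps)\to h^i(g)$ increases as $g$ runs along the chain. Hence the kernel of
\[
h^i(f_0-2\eps)\to h^i(f_1-\eps)
\]
maps to zero in $h^i(f_0)$. Taking the colimit in $\eps$, we see that $h^i(f_0)\to h^i(f_1)$ is a monomorphism.

Now subtract $\eps$ from the chain. For $i\geq-1$, the image of $h^i(g)\to h^i(f_1)$ increases along it. Hence the image of $h^i(f_1-2\eps)$ is contained in that of $h^i(f_0)$. Taking the colimit, we see that $h^i(f_0)\to h^i(f_1)$ is an epimorphism. So $f_0$ and $f_1$ satisfy \eqref{eq:coh}.
\end{proof}

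\subsection{End of the proof}\label{sse:end}
\begin{proof}[Proof of Theorem~\ref{thm:crit}~{\rm(ii)}]
Let $g_0,g_1$ be affine functions of $s$ with negative slopes, such that $g_0<g_1$ on $[a,b]$. We first show that
\begin{equation}\label{eq:fib}
\fib\bigl(T_{g_0}G_{[a,b)}\to T_{g_1}G_{[a,b)}\bigr)\in\E^{<c}.
\end{equation}
For $g$ on the segment from $g_0$ to $g_1$, the gradings of $T_gG$ off the singular set have level $\leq c-2\eta$, with $\eta>0$ fixed.

Choose finitely many functions $\chi_j\geq0$ on $Y$, compactly supported in charts and over $I\cap\{g_0<g_1\}$. We ask that $\sum\chi_j\leq1$, with equality near the projection of $\ms(G)\cap\{a\leq s\leq b\}$. Set $w_j=\chi_j(g_1-g_0)$. By (Q3), the morphism in \eqref{eq:fib} is the restriction to $[a,b)$ of the composite of the morphisms
\[
G_j\to T_{w_j}G_j,\qquad G_j=T_{g_0+w_1+\dots+w_{j-1}}G.
\]
After subdividing the segment, the $w_j$ are as small as we wish in the $C^2$ norm. In particular, the gradings of $G_j$ have level $\leq c-\eta$. Multiply $w_j$ by a fixed cut-off function in $(\xi,t)$, equal to $1$ on a large compact set. This gives a function $f\in\N$, for a fixed $B$, and $G_j^f\simeq T_{w_j}G_j$ by (Q2). The radius of $\N$ is uniform along the segment, by \S\ref{sse:small}. So \eqref{eq:fib} follows from Proposition~\ref{pro:remove} and Lemma~\ref{lem:cut}.

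Take now $g_1=-\eps(s-a)$ and $g_0=g_1-2(s-a)-1$. The slope of $g_0$ is $<-1$. Applying \eqref{eq:fib} to $T_{-s}G$ and $c-1$, we get
\[
T_{g_0}G_{[a,b)}\simeq\varinjlim_{r\to+\infty}\fib\bigl(T_{g_0}G_{[a,b)}\to T_{g_0+r}G_{[a,b)}\bigr)\in\E^{<c-1}.
\]
The cone of the morphism in \eqref{eq:fib} also belongs to $\E^{<c-1}$. Hence $T_{g_1}G_{[a,b)}\in\E^{<c-1}$. It remains to let $\eps$ decrease to $0$ and to use \eqref{eq:colim}.
\end{proof}

\section{Mean curvature flow}\label{se:flow}

We construct here the flow as a truncation of its initial value, and we identify it with geometric flows by the criterion of Section~\ref{se:crit}.

\subsection{Existence}
\begin{definition}
Let $a<b\leq+\infty$, where $(a,+\infty]$ stands for $(a,+\infty)$. An object $G\in\E(Y)$ is a \emph{supersolution} from $a$ to $b$ if $G_{(a,b]}\in\E^{\geq0}$. It is a \emph{subsolution} if $G_{[a,b)}\in\E^{<-1}$. It is a \emph{solution} if it is both.
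\end{definition}

By Lemma~\ref{lem:cut}, these properties pass to smaller intervals.

\begin{lemma}\label{lem:comp}
Let $G$ be a subsolution from $a$ to $b$. The restriction map
\[
\Hom(G_{[a,b)},G'_{[a,b)})\to\Hom(G|_a,G'|_a)
\]
is injective if $G'_{(a,b]}\in\E^{\geq-1}$, and bijective if $G'$ is a supersolution.
\end{lemma}
\begin{proof}
The source equals $\Hom(G_{[a,b)},G'_{[a,b]})$. Apply $\Hom(G_{[a,b)},\ast)$ to the triangle $G'_{(a,b]}\to G'_{[a,b]}\to G'_{\{a\}}$.
\end{proof}

\begin{theorem}\label{thm:exist}
For any $F\in\E(M)$, there is a solution $G$ from $0$ to $+\infty$, supported in $\{s\geq0\}$, with $G|_0\simeq F$. It is unique up to a unique isomorphism, and functorial in $F$. Its gradings at regular points with $s>0$ have level $0$. Setting $\Fl_sF=G|_s$, one has
\[
\Fl_{s+s'}\simeq\Fl_{s'}\circ\Fl_s,\qquad
\Fl_s\circ T_r\simeq T_r\circ\Fl_s,\qquad
\Fl_s(F[1])\simeq T_s(\Fl_sF)[1].
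\]
\end{theorem}
\begin{proof}
Let $i$ be the embedding of $\{s=0\}$. Consider the truncation triangle
\[
A\to i_*F[-1]\to B\xrightarrow{+1},\qquad A\in\E^{<0},\quad B\in\E^{\geq0}.
\]
The first morphism factors through $A_{[0,+\infty)}$, which is in $\E^{<0}$ by Lemma~\ref{lem:cut}. By the universal property of $A$, it is a retract of $A_{[0,+\infty)}$. So $A$ and $B$ are supported in $\{s\geq0\}$.

By the same lemma, $B_{(0,+\infty)}\in\E^{\geq0}$. Hence $B_{\{0\}}\in\E^{\geq-1}$. But $T_{rs}B_{\{0\}}\simeq B_{\{0\}}$ for all $r$. So $B_{\{0\}}\simeq0$ by Proposition~\ref{pro:t}~(ii) and (iii). Thus $G=A[1]$ satisfies $G|_0\simeq F$ and $G_{(0,+\infty)}\simeq B$. It is a solution.

Uniqueness and functoriality follow from Lemma~\ref{lem:comp}. The assertion on levels follows from Proposition~\ref{pro:nec}. The three isomorphisms follow from uniqueness, since solutions are preserved by translation in $s$, by $T_r$, and by $G\mapsto T_sG[1]$.
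\end{proof}

\subsection{Uniqueness through singularities}
\begin{theorem}\label{thm:unique}
Let $G$ be tame over $I$ with singular set $Z$. Assume that its gradings off $Z$ have level $0$. Then
\[
G|_b\simeq\Fl_{b-a}(G|_a)\quad\text{for all }a\leq b\text{ in }I.
\]
If $G'$ is another such object, any isomorphism $G|_a\simeq G'|_a$ extends uniquely to an isomorphism over $I\cap[a,+\infty)$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:crit}, $G$ and $G'$ are solutions from $a$ to $b'$ for any $b'>a$ in $I$. Apply Lemma~\ref{lem:comp} in both directions.
\end{proof}

Thus, a surgery which is realized by a tame sheaf is determined by the sheaf at any earlier time. Smooth flows may also be started at the end point of their interval of existence.

\begin{corollary}\label{cor:smooth}
Let $(\Lambda_s)_{0\leq s<T}$ be a smooth family of compact embedded graded Legendrians of $J^1M$, satisfying $\p=0$. Let $F\in\E(M)$ have $\ms(F)=\Lambda_0$, with the given grading as its only one. Then $\ms(\Fl_sF)=\Lambda_s$ for $s<T$.
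\end{corollary}
\begin{proof}
Extend the family smoothly to small negative times. Extend it to an ambient contact isotopy, and apply \cite{GKS12} to $F$. This gives a tame object $G$ with $Z=\varnothing$, $G|_0\simeq F$ and $\ms(G|_s)=\Lambda_s$.

The level of $G$ is zero for $s\geq0$, and tends uniformly to $0$ as $s\uparrow0$. Let $b<T$ and $\eps>0$. By Theorem~\ref{thm:crit}, $T_{\eps(s-b)}G$ is a supersolution from $0$ to $b$, and $T_{-\eps s}G$ is a subsolution. As $\eps$ decreases to $0$, both functions increase to $0$ on $[0,b]$. So $G$ is a solution, by \eqref{eq:colim} and Proposition~\ref{pro:t}~(iv). We conclude by Lemma~\ref{lem:comp}.
\end{proof}

\subsection{Contraction and extinction}
\begin{theorem}\label{thm:metric}
Let $F,F'\in\E(M)$ and $s\geq0$.
\begin{itemize}
\item[(i)] One has $d(\Fl_sF,\Fl_sF')\leq d(F,F')$.
\item[(ii)] If $F\to T_eF$ vanishes, then $\Fl_sF\simeq0$ for $s>e$.
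\item[(iii)] Assume that $\ms(F)$ is a compact Legendrian submanifold, with phases in $[\theta_-,\theta_+]$. Then
\[
d(\Fl_sF,T_{\theta_-s}F)\leq(\theta_+-\theta_-)s.
\]
In particular, $\Fl_sF$ and $F$ are isomorphic modulo torsion objects.
\end{itemize}
\end{theorem}
\begin{proof}
Let $G$ be the solution starting from $F$.

(i) By Lemma~\ref{lem:comp}, the functor $\Fl_s$ sends $F\to T_rF$ to the natural morphism $\Fl_sF\to T_r\Fl_sF$. So it preserves interleavings.

(ii) Let $e'>e$. Choose $g(s)\geq0$ with $g(0)=e$, $g(e')=0$ and $g'\geq-1$. Then $T_gG_{(0,+\infty)}\in\E^{\geq-1}$. The morphism $G\to T_gG$ vanishes at $s=0$, hence it vanishes by Lemma~\ref{lem:comp}. At $s=e'$ it is the identity of $\Fl_{e'}F$.

(iii) Let $G^0$ be the inverse image of $F$ on $Y$. By Theorem~\ref{thm:crit}, on any bounded interval $T_{\theta_-s}G^0$ is a subsolution and $T_{\theta_+s}G^0$ is a supersolution. So the identity of $F$ extends to morphisms
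\[
T_{\theta_-s}G^0\to G\to T_{\theta_+s}G^0\to T_{(\theta_+-\theta_-)s}G,
\]
of which the third is a translate of the first. The composite of two consecutive ones goes from a subsolution to a supersolution, and is the identity at $s=0$. By Lemma~\ref{lem:comp}, it is the natural morphism.
\end{proof}

By \cite{AI20}, the hypothesis of (ii) holds if $\ms(F)$ projects into a compact subset of $T^*M$ of displacement energy $<e$.

\subsection{Barriers}
Assume now that $\theta$ is as in Example~\ref{ex:CY}. For $F\in\E(M)$, let $L(F)$ be the closure of the projection of $\ms(F)$ to $T^*M$. For a function $f$ on $T^*M$ and a Lagrangian plane $\ell$, let $\Delta_\ell f$ be the trace on $\ell$ of the Riemannian Hessian of $f$.

\begin{theorem}\label{thm:barrier}
Let $f(z,s)$ be a function on $T^*M\times\R$ which, locally uniformly in $s$, is independent of $z$ outside a compact set. Assume that
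\[
\pi\,\partial_sf<\Delta_\ell f\quad\text{whenever $f=0$ and $\ell\subset\ker d_zf$.}
\]
If $f(\cdot,0)\leq0$ on $L(F)$, then $f(\cdot,s)\leq0$ on $L(\Fl_sF)$ for all $s\geq0$.
\end{theorem}
\begin{proof}
Set $H=\exp(-C(s)-1/f)$ where $f>0$, and $H=0$ elsewhere. Where $f>0$, one has
\[
\pi\,\partial_sH-\Delta_\ell H
=H\Bigl(-\pi C'+\frac{\pi\,\partial_sf-\Delta_\ell f}{f^2}-\frac{1-2f}{f^4}\,\bigl|d_zf|_\ell\bigr|^2\Bigr).
\]
By the hypothesis and compactness, the sum of the last two terms is bounded above, locally uniformly in $s$. We choose $C$ so that $\pi\,\partial_sH\leq\Delta_\ell H$ everywhere.

The flow $(\Phi_\lambda)$ of $H$ is admissible and non-negative. Along it, $\sigma$ varies at the rate $\partial_sH$. Since $\Omega$ is parallel, the angle $\pi\theta(\ell)$ varies at the rate $\Delta_\ell H$. So levels do not increase, and $K_{\Phi_\lambda}$ preserves $\E^{<-1}$ for $\lambda\geq0$.

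Let $G$ be the solution starting from $F$. Then $G^\infty=\varinjlim_\lambda K_{\Phi_\lambda}G$ is a subsolution. The morphism $G\to G^\infty$ is invertible at $s=0$, since $H$ and $dH$ vanish on $L(F)\times\{0\}$. By Lemma~\ref{lem:comp}, it has a retraction. Hence $\ms(G)\subset\ms(G^\infty)$.

All the morphisms $G^\infty\to K_{\Phi_\lambda}G^\infty$ are invertible. So $H=0$ on $\ms(G^\infty)$, by (Q3). We conclude by the estimate for the microsupport of a restriction (\cite[Corollary 6.4.4]{KS90}).
\end{proof}

For $n\geq2$, the Stenzel metric on $T^*S^n$ fits into Example~\ref{ex:CY} after a radial rescaling of the fibres. Let $L\subset T^*S^n$ be a closed connected exact Lagrangian submanifold. By \cite{Gui23}, there is $F\in\E(S^n)$, equal to $0$ for $t\ll0$ and to $\kk$ for $t\gg0$, which is simple along a Legendrian lift $\ms(F)$ of $L$.

\begin{corollary}
With these notations, the sets $L(\Fl_sF)$ are compact and meet every cotangent fibre. They coincide with the mean curvature flow of $L$ at time $s/\pi$ as long as this flow is smooth and embedded. As $s\to+\infty$, they tend to the zero section in the Hausdorff distance.
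\end{corollary}
\begin{proof}
Let $\psi$ be the square of the distance to the zero section. By \cite{TW18}, its Hessian is positive definite where $\psi>0$. Take $R>\max_L\psi$. Choose a smooth function $m$ on $[0,R]$, vanishing at both ends, with $0<m(r)<\min_{\{\psi=r\}}\Delta_\ell\psi$ in between. Let $r\colon\R\to(0,R)$ solve $\pi r'=-m(r)$, with $r(0)\geq\max_L\psi$.

Apply Theorem~\ref{thm:barrier} to $\psi-r(s)$, made constant in $z$ far beyond $\{\psi\leq R\}$. We get $L(\Fl_sF)\subset\{\psi\leq r(s)\}$, and $r(s)\to0$.

If $L(\Fl_sF)$ missed the fibre over $x$, then $\Fl_sF$ would vanish near $x$. By Theorem~\ref{thm:metric}~(iii), the restriction of $F$ to $x$ would be torsion. This is impossible, since $F=\kk$ for $t\gg0$. The convergence follows. The agreement with the smooth flow is Corollary~\ref{cor:smooth}.
\end{proof}

\end{document}
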